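\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{tikz-cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\M}{\mathbf M}
\newcommand{\unit}{\mathbf 1}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\MGL}{\mathbf{MGL}}
\newcommand{\BP}{\mathbf{BP}}
\newcommand{\bb}{\mathbf b}
\newcommand{\T}{\mathsf T}
\newcommand{\cX}{\mathcal X}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
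\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Um}{Um}

\title{On algebraic and topological vector bundles over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n=\R[x_0,\dots,x_n]/(x_0^2+\dots+x_n^2-1)$. We prove that, for all $n$ and $r$, the isomorphism classes of projective $A_n$-modules of rank $r$ are in bijection with those of real vector bundles of rank $r$ on the sphere $S^n$. This was known stably, by work of Fossum and Swan, and in all ranks for $n\le 3$. The proof carries Heard's comparison of motivic and $C_2$-equivariant slice towers over to motivic spaces. As a further consequence, the homotopy group $\pi_n(S^{r-1})$ is identified with the set of elementary orbits of unimodular rows of length $r$ over $A_n$, provided $r\ge3$ and $n\ne 2r-2$.
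\end{abstract}

\maketitle

\section{Introduction}

Let $A_n=\R[x_0,\dots,x_n]/(x_0^2+\dots+x_n^2-1)$ be the ring of polynomial functions on the $n$-sphere. A finitely generated projective $A_n$-module determines a real vector bundle on $S^n$, which gives a map on isomorphism classes
\begin{equation}\label{eq:main}
\Vect_r(A_n)\longrightarrow \Vect_r^{\mathrm{top}}(S^n).
\end{equation}
This map has been a standard source of examples in commutative algebra since the work of Swan \cite{Sw62}, and it is an old question whether it is a bijection. Fossum \cite{Fos} proved that every bundle on $S^n$ is stably algebraic. Swan \cite{Sw85} proved that $K_0(A_n)\cong KO^0(S^n)$, which settles the case $r>n$. Outside the stable range the known results are for small $n$. For $n=2$ surjectivity is due to Moore \cite{Moo} and bijectivity to Barge--Ojanguren \cite{BO}; see also \cite{Sw93}. The case $n=3$ is due to Fasel \cite{Fas3}. Obstruction theory in motivic homotopy theory reaches the first few ranks outside the stable range, both for complex spheres \cite{AF} and for real varieties \cite{FasU,AFL,BFL}. It cannot be continued one homotopy sheaf at a time, since the target of \eqref{eq:main} involves the unstable homotopy groups of spheres.

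What is needed is a comparison that does not compute either side. A model for this is the work of Heard \cite{Heard}. He showed that the $C_2$-equivariant Betti realization functor $\Re$ carries the slice tower of algebraic cobordism $\MGL$, and of its quotients, to the slice tower of Real bordism $M\R$ and its quotients. His method is to check the assertion on slices and then pass up the tower. The resulting map of spectral sequences matches the motivic differentials $\tau^{2^m}\mapsto v_m\rho^{2^{m+1}-1}$ with the equivariant ones.

To see why this is relevant, consider the real quadric of dimension three with no real points. Its mod $2$ Bredon cohomology contains a class $\tau^{-1}\rho^2$ of bidegree $(2,1)$ that does not come from motivic cohomology, so realization is not an isomorphism in the degrees where Chern classes live. However, this class supports a slice differential, and so it is invisible to $M\R$. We show that such cancellation occurs for all real quadrics, and that it persists for unstable targets such as $BSL_r$. The outcome is the following.

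\begin{thm}\label{thm:A}
For all $n,r\ge1$ the map \eqref{eq:main} is a bijection. For $n\ge3$ the same is true for projective $A_n\otimes_\R\C$-modules and complex vector bundles on $S^n$.
\end{thm}

As far as we know, the assertion for all ranks was open for every $n\ge4$. We in fact classify oriented bundles of every rank on any smooth affine real quadric, and on a larger class of varieties; see Theorem~\ref{thm:bundles}. The same argument gives an algebraic description of the homotopy groups of spheres. Write $\Um_r(A)$ for the set of unimodular rows of length $r$ over $A$, and $\mathrm E_r(A)$ for the group generated by the elementary matrices.

\begin{thm}\label{thm:B}
Let $n\ge1$ and $r\ge3$. Evaluation at real points gives a surjection
\[
\Um_r(A_n)/\mathrm E_r(A_n)\longrightarrow \pi_n(S^{r-1}),
\]
which is a bijection if $n\ne 2r-2$.
\end{thm}

\subsection*{Outline of the proof}
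A sufficiently connected motivic space $Y$ is the limit of a tower of principal fibrations with infinite loop spaces $\Omega^\infty K_i$ as fibers. We construct this tower in Section~\ref{sec:spaces}. There we also introduce a condition on slices which says, roughly, that an object is built from spheres $S^{a,b}$ with $a\le 2b$.

In Section~\ref{sec:loops} we prove that $\Omega^\infty$ preserves this condition, so that it passes from $Y$ to the spectra $K_i$. The inputs are the Freudenthal theorem of Asok--Bachmann--Hopkins \cite{ABH} and Bachmann's description of the affine Grassmannian \cite{BacGr}. We then use Heard's method of checking on slices to show that $\Re$ commutes with $\Omega^\infty$ on the spectra that occur.

Section~\ref{sec:stable} compares motivic and equivariant cohomology with coefficients in such spectra. We first treat $\MGL$, through the cohomology of Rost motives, and then descend. In Section~\ref{sec:bundles} we combine these results. They reduce the problem to rational motivic cohomology, where it is elementary.

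The idea of comparing algebraic and topological bundles through a resolution of the classifying space comes from the program of Asok, Fasel and Hopkins for complex cellular varieties, which is based on Hopkins's Wilson space hypothesis \cite{AFHp}. We do not assume that hypothesis. Theorem~\ref{thm:loops} is a one-sided estimate in the same spirit, and it is included as a tool; related Eilenberg--Moore arguments appear in \cite{BH}. The reduction modulo $\rho$ in Section~\ref{sec:descent} is modeled on \cite{BGI}, and the algebraic cobordism of Rost motives was first computed by Vishik--Yagita \cite{VY}.

\subsection*{Conventions}
We work with $\infty$-categories, over the field $\R$. A variety is a smooth separated $\R$-scheme of finite type. In particular, smooth complex varieties are varieties, and we write $X_\C$ for $X\times\Spec\C$. The symbol $X(\C)$ denotes the $C_2$-space of $\C$-points of the $\R$-scheme $X$.

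An object is $c$-connective if its homotopy groups, or sheaves, vanish in degrees below $c$. We write $f_q$ and $s_q$ for effective covers and slices, and $\M A$ for the motivic Eilenberg--Mac Lane spectrum of $A\in\mathcal D(\Z)$. Mapping spaces are denoted by $\Map$ and mapping spectra by $\map$. The letter $\ell$ always denotes a prime.

\section{Slices of motivic spaces}\label{sec:spaces}

In this section we resolve a motivic space by infinite loop spaces, and introduce the condition on slices that is used throughout.

\subsection{Connectivity and effectivity}

\begin{defn}
Let $c,q\ge0$. A motivic spectrum has \emph{type $(c,q)$} if it lies in the subcategory generated under colimits and extensions by the spectra $\Sigma^{c+q,q}\Sigma^\infty U_+$, for $U$ a variety. A pointed motivic space has \emph{type $(c,q)$} if it lies in the class generated under colimits and cofiber extensions by the spaces $S^{c+q,q}\wedge U_+$.
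\end{defn}

The spaces of type $(c,q)$ are the weakly $S^{c+q,q}$-cellular spaces of \cite{ABH}. The condition becomes stronger as $c$ and $q$ increase. If $Y$ has type $(c,q)$, then so does $\Sigma^\infty Y$. Checking on generators, one sees that the realization of an object of type $(c,q)$ has $c$-connective fixed points and a $(c+q)$-connective underlying object.

By \cite[Proposition 4]{BacSl}, a spectrum has type $(c,q)$ if and only if it is $c$-connective and $q$-effective. Moreover, the connectivity of an effective spectrum is detected by its homotopy sheaves of weight zero, and $f_q$ preserves $c$-connectivity. Hence so do $s_q$ and $E\mapsto E/f_qE$.

Write $M(E)=\M\Z\otimes E$, and $M(Y)=M(\Sigma^\infty Y)$ for a pointed space $Y$. Recall that $s_0\unit\simeq\M\Z$ \cite{Lev} and that $\M\Z$ is cellular \cite{Hoy}. Thus $I=\fib(\unit\to\M\Z)$ is cellular of type $(0,1)$, and every $E$ is filtered by the cofiber sequences
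\begin{equation}\label{eq:I}
I^{\otimes j+1}\otimes E\to I^{\otimes j}\otimes E\to I^{\otimes j}\otimes M(E).
\end{equation}
If $E$ is $w$-effective, then $s_wE\simeq s_wM(E)$. Consequently an effective $E$ is $q$-effective if and only if $M(E)$ is.

\begin{thm}[Asok--Bachmann--Hopkins]\label{thm:abh}
Let $c,q\ge2$.
\begin{enumerate}
\item If a spectrum $E$ has type $(c,q)$, then so does $\Omega^\infty E$.
\item If the fiber and base of a fiber sequence have type $(c,q)$, then so does the total space.
\item If $Y$ has type $(c+i,q+j)$ with $i,j\ge0$, then $\Omega^{i+j,j}Y$ has type $(c,q)$.
\item If $Y$ has type $(c,q)$, then the fibers of $Y\to\Omega^{2,1}\Sigma^{2,1}Y$ and of $Y\to\Omega^\infty\Sigma^\infty Y$ have type $(\min(2c,c+q)-1,\,2q)$.
\end{enumerate}
\end{thm}

Parts (1)--(3) belong to the calculus of weakly cellular classes in \cite[Sections 3 and 4]{ABH}. The first half of (4) is \cite[Theorem 1]{ABH}. The second half follows by applying the first to each $\Sigma^{2j,j}Y$, using (2) and (3), and passing to the colimit.

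\begin{lem}\label{lem:bar}
Let $F\to Y\to B$ be a fiber sequence of pointed motivic spaces, with $B$ of type $(2,2)$. Put $V=\Sigma\Sigma^\infty\Omega B$ and $K=\fib(\Sigma^\infty Y\to\Sigma^\infty B)$.
\begin{enumerate}
\item $\Sigma^\infty B$ has an exhaustive increasing filtration with quotients $V^{\otimes k}$, $k\ge1$. Likewise $K$ has one with quotients $\Sigma^\infty F\otimes V^{\otimes k}$, $k\ge0$, whose first stage is the canonical map $\Sigma^\infty F\to K$.
\item $V$ has type $(2,1)$.
\item $\Re F\to\Re Y\to\Re B$ is a fiber sequence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G=\Omega B$. As $B$ is connected, descent along its base point gives $B\simeq|G^{\times\bullet}|$ and $Y\simeq|F\times G^{\times\bullet}|$. The skeletal filtrations give (1). Realization preserves colimits and finite products, hence these bar constructions, and (3) follows.

Since $G$ is connected, $V$ has type $(2,0)$. Suppose that $s_0V$ is $j$-connective, with $j\ge2$. Then $s_0(V^{\otimes k})\simeq s_0((s_0V)^{\otimes k})$ is $kj$-connective. As $s_0\Sigma^\infty B=0$, part (1) shows that $\Sigma s_0V$ is $2j$-connective. By induction $s_0V=0$, which proves (2).
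\end{proof}

We now attach a tower $Y\to P_i$ to a pointed space $Y$, functorially in $Y$. Put $P_0=*$. Given $Y\to P_i$, put
\[
K_i=\fib(\Sigma^\infty Y\to\Sigma^\infty P_i),\qquad P_{i+1}=\fib(P_i\to\Omega^\infty\Sigma K_i).
\]
The second map is adjoint to the boundary map $\Sigma^\infty P_i\to\Sigma K_i$. It is canonically null on $Y$, which defines $Y\to P_{i+1}$. Let $F_i=\fib(Y\to P_i)$.

\begin{lem}\label{lem:tower}
Suppose $Y$ has type $(c,q)$ with $c,q\ge2$. Then $P_i$ has type $(c,q)$, while $F_i$ and $K_i$ have type $(c+i,q+i)$.
\end{lem}

\begin{proof}
Assume the claims for $P_i$ and $F_i$. By Lemma~\ref{lem:bar}, $K_i$ has type $(c+i,q+i)$ and $K_i/\Sigma^\infty F_i$ has type $(c+i+2,q+i+1)$. The fiber sequence $\Omega^\infty K_i\to P_{i+1}\to P_i$ shows that $P_{i+1}$ has type $(c,q)$. The space $F_{i+1}$ is the fiber of the composite $F_i\to\Omega^\infty\Sigma^\infty F_i\to\Omega^\infty K_i$, so there is a fiber sequence
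\[
\fib(F_i\to\Omega^\infty\Sigma^\infty F_i)\to F_{i+1}\to\Omega^\infty\Sigma^{-1}(K_i/\Sigma^\infty F_i).
\]
By Theorem~\ref{thm:abh} both outer terms have type $(c+i+1,q+i+1)$, and hence so does $F_{i+1}$.
\end{proof}

\subsection{Tate spectra}

Since $s_0\unit\simeq\M\Z$, the functor $A\mapsto\M A$ from $\mathcal D(\Z)$ to $\SH(\R)$ is fully faithful. Its image is therefore closed under colimits and extensions. The slices of an $\M\Z$-module can be computed in $\M\Z$-modules \cite[Section 2.2]{Heard}.

\begin{defn}
Let $E$ be an effective spectrum. We call $E$ \emph{Tate} if every slice of $M(E)$ has the form
\[
s_wM(E)\simeq\Sigma^{2w,w}\M A_w,\qquad A_w\in\mathcal D(\Z).
\]
We say that $E$ \emph{satisfies $\T(e,N)$} if, for each $w<N$, the slice has this form with $A_w$ a bounded complex of finitely generated free abelian groups in homological degrees $\le-e$. We write $\T(e)$ for $\T(e,\infty)$. These terms are applied to a pointed space through its suspension spectrum.
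\end{defn}

For example, $S^{a,b}$ satisfies $\T(2b-a)$, the spectrum $\MGL$ satisfies $\T(0)$, and an $N$-effective spectrum satisfies $\T(e,N)$ for all $e$. The following properties are immediate.
\begin{itemize}
\item $\T(e,N)$ is closed under extensions and retracts.
\item $\Sigma^{a,b}$ turns $\T(e,N)$ into $\T(e+2b-a,N+b)$.
\item If $E$ and $E'$ are $1$-effective and satisfy $\T(e,N-1)$ and $\T(0,N-1)$ respectively, then $E\otimes E'$ satisfies $\T(e,N)$.
\end{itemize}
By \eqref{eq:I} and the cellularity of $\M\Z$, the spectrum $E$ is Tate if and only if each $s_wE$ is itself of the form $\Sigma^{2w,w}\M A$. In particular $f_NE$ and $E/f_NE$ are Tate when $E$ is.

\begin{lem}\label{lem:fib}
In the situation of Lemma~\ref{lem:bar}, suppose that $F$ also has type $(2,2)$, and let $e\ge0$.
\begin{enumerate}
\item If $B$ satisfies $\T(e,N)$, then $\Omega B$ satisfies $\T(e+1,N)$.
\item If $B$ satisfies $\T(0,N-1)$, then $F$ satisfies $\T(e,N)$ if and only if $K$ does.
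\item If $F$ and $B$ satisfy $\T(e,N)$, then so does $Y$.
\item If $F$ satisfies $\T(1,N)$ and $Y$ satisfies $\T(0,N)$, then $B$ satisfies $\T(0,N)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $N$. Since $V$ is $1$-effective, only finitely many quotients of the filtrations in Lemma~\ref{lem:bar} contribute to a given slice.

For (1) we may assume that $V$ satisfies $\T(e,N-1)$. Then $V^{\otimes k}$ satisfies $\T(e,N)$ for $k\ge2$, and hence so does $\Sigma^\infty B/V$. The cofiber sequence $\Sigma^{-1}(\Sigma^\infty B/V)\to V\to\Sigma^\infty B$ shows that $V$ satisfies $\T(e,N)$.

For (2) we may assume that $F$ satisfies $\T(e,N-1)$. By (1), $V$ satisfies $\T(0,N-1)$. Hence $K/\Sigma^\infty F$ and its desuspension satisfy $\T(e,N)$, and both implications follow.

Part (3) follows from (2). For (4) we may assume that $B$ satisfies $\T(0,N-1)$. By (2) the spectrum $\Sigma K$ then satisfies $\T(0,N)$, and $\Sigma^\infty B$ is an extension of $\Sigma K$ by $\Sigma^\infty Y$.
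\end{proof}

\begin{lem}\label{lem:cells}
Let $E$ be a spectrum of type $(c,q)$ that satisfies $\T(e,N)$, with $q\le N<\infty$. Then $E$ is a finite iterated extension of spheres $S^{b+i,b}$, with $q\le b<N$ and $c\le i\le b-e$, and of spectra of type $(c,N)$. If $E$ is Tate, the latter can be chosen to be Tate.
\end{lem}

\begin{proof}
We use descending induction on $c$. For $b<N$ the complex $A_b$ has homology in degrees $\ge c-b$, so it vanishes unless $c\le b-e$. If $c\ge N-e$, then $M(E)$ is $N$-effective, and so $E$ has type $(c,N)$.

Otherwise, for each $b<N$ choose finitely many generators of $H_{c-b}(A_b)$. If $c=b-e$, then $A_b$ is a free group concentrated in this degree, and we choose a basis. The maps
\[
f_bE\to f_bM(E)\to s_bM(E)
\]
have $c$-connective fibers. Hence the generators lift to maps $S^{b+c,b}\to E$. Let $E'$ be the cofiber of the sum of all these maps. It satisfies $\T(e,N)$, and $M(E')/f_NM(E')$ is $(c+1)$-connective.

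By \eqref{eq:I}, the spectrum $E''=E'/f_NE'$ is a finite extension of the quotients by $f_N$ of the spectra $I^{\otimes j}\otimes(M(E')/f_NM(E'))$. It is therefore $(c+1)$-connective. It also satisfies $\T(e,N)$, so the inductive hypothesis applies to it. Finally, $f_NE'$ has type $(c,N)$, and it and $E''$ are Tate if $E$ is.
\end{proof}

\section{Slices of infinite loop spaces}\label{sec:loops}

We now show that $\Omega^\infty$ preserves the conditions $\T(e)$, and that it commutes with Betti realization on Tate spectra.

\subsection{Loops on punctured affine space}

Recall that $\A^{s+1}\setminus0\simeq S^{2s+1,s+1}$. For $s\ge2$ put $J_s=\Omega^{1,1}S^{2s+1,s+1}$. This space has type $(s,s)$.

\begin{prop}\label{prop:J}
The space $J_s$ satisfies $\T(0)$.
\end{prop}

\begin{proof}
Let $L_s=\Omega^{1,1}SL_s$. The fiber sequence $SL_s\to SL_{s+1}\to\A^{s+1}\setminus0$ of \cite{Mor,AHW} gives a fiber sequence $L_s\to L_{s+1}\to J_s$.

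By Bachmann \cite{BacGr}, $L_s$ is equivalent to the affine Grassmannian of $SL_s$, naturally in $s$, and $M((L_s)_+)$ is a sum of copies of $\Sigma^{2w,w}\M\Z$ indexed by the Schubert cells. The affine Grassmannian has the homotopy type of $\Omega SU(s)$ \cite[Chapter 8]{PS}, so the summand of weight $w$ is $\Sigma^{2w,w}\M H_{2w}(\Omega SU(s))$. There are no nonzero module maps between summands of different weights. The map $H_*(\Omega SU(s))\to H_*(\Omega SU(s+1))$ is the inclusion $\Z[b_1,\dots,b_{s-1}]\subset\Z[b_1,\dots,b_s]$ \cite{Bott}. Hence there is a retraction $M((L_{s+1})_+)\to M((L_s)_+)$.

For a Nisnevich sheaf of spaces $U$ over $J_s$, this retraction and the two projections define a map
\[
M\bigl((L_{s+1}\times_{J_s}U)_+\bigr)\to M((L_s)_+)\otimes_{\M\Z}M(U_+).
\]
Both sides preserve colimits in $U$, and the map is an equivalence when $U\to J_s$ factors through the base point. As $J_s$ is connected, it is a colimit of such objects $U$. Thus the map is an equivalence for $U=J_s$. It follows that $M(J_s)$ is a retract of $M((L_{s+1})_+)$.
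\end{proof}

\begin{cor}\label{cor:Phi}
For $s\ge3$, the fiber $\Phi_s$ of $S^{2s-1,s}\to\Omega^{2,1}S^{2s+1,s+1}$ has type $(2s-3,2s)$ and satisfies $\T(2)$.
\end{cor}

\begin{proof}
The type is given by Theorem~\ref{thm:abh}(4). The target $B=\Omega J_s$ has type $(s-1,s)$ and satisfies $\T(1)$ by Lemma~\ref{lem:fib}(1). The fiber $K$ of $S^{2s-1,s}\to\Sigma^\infty B$ is $2s$-effective by Lemma~\ref{lem:bar}. For $w\ge2s$ we have $s_wM(K)\simeq\Sigma^{-1}s_wM(B)$. So $K$ satisfies $\T(2)$, and Lemma~\ref{lem:fib}(2) applies.
\end{proof}

\subsection{The estimate on slices}

\begin{thm}\label{thm:loops}
Let $e\ge0$. If a spectrum $E$ of type $(2,2)$ satisfies $\T(e)$, then so does $\Omega^\infty E$. If a space $Y$ of type $(2,2)$ satisfies $\T(e)$, then so do all the terms $K_i$ and $P_i$ of its tower.
\end{thm}

\begin{proof}
We prove the following statement by induction on $d$.
\begin{itemize}
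\item[$(*_d)$] For all $q\ge2$ and $e\ge0$, if $E$ has type $(2,q)$ and satisfies $\T(e,q+d)$, then $\Omega^\infty E$ satisfies $\T(e,q+d)$.
\end{itemize}
The case $d=0$ is Theorem~\ref{thm:abh}(1). Assume $(*_d)$.

\emph{Step 1.} Let $Y$ have type $(2,q)$ and satisfy $\T(e,q+d)$. We claim that all $K_i$ and $P_i$ satisfy $\T(e,q+d)$. If $P_i$ does, then so does $K_i$, which is an extension of $\Sigma^\infty Y$ by $\Sigma^{-1}\Sigma^\infty P_i$. Then $\Omega^\infty K_i$ does by $(*_d)$, and $P_{i+1}$ does by Lemma~\ref{lem:fib}(3).

\emph{Step 2.} Let $b\ge2$, $j\ge0$ and $s=b+j+1$, and abbreviate $\Omega^{2j+1,j+1}$ to $\Omega'$. We claim that $\Omega'\Phi_s$ satisfies $\T(1,b+d+1)$.

Consider the tower of $Y=\Phi_s$. By Corollary~\ref{cor:Phi}, Lemma~\ref{lem:tower} and Step 1, each $K_i$ has type $(2s-3,2s)$ and satisfies $\T(2,2s+d)$. Put $q=2b+j+1$. Then $\Sigma^{-2j-1,-j-1}K_i$ has type $(2b+j-1,q)$ and satisfies $\T(1,q+d)$. By $(*_d)$, the space $\Omega'\Omega^\infty K_i$ satisfies $\T(1,q+d)$. By Lemma~\ref{lem:fib}(3), so does each $\Omega'P_i$. The space $\Omega'F_d$ has type $(2,q+d)$, and so it satisfies the same condition. The fiber sequence $\Omega'F_d\to\Omega'\Phi_s\to\Omega'P_d$ now proves the claim, since $q\ge b+1$.

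\emph{Step 3.} Let $b\ge2$ and put $Z_j=\Omega^{2j+1,j+1}S^{2s-1,s}$, where again $s=b+j+1$. These spaces have type $(b,b)$, and they form a sequence
\[
J_b=Z_0\to Z_1\to Z_2\to\cdots
\]
with colimit $\Omega^\infty S^{2b,b}$. The fiber of $Z_j\to Z_{j+1}$ is the space of Step 2. By Proposition~\ref{prop:J} and Lemma~\ref{lem:fib}(4), every $Z_j$ satisfies $\T(0,b+d+1)$. The fibers are increasingly effective, so each slice of $M(Z_j)$ stabilizes. Hence $\Omega^\infty S^{2b,b}$ satisfies $\T(0,b+d+1)$. By Lemma~\ref{lem:fib}(1), the space $\Omega^\infty S^{b+i,b}$ satisfies $\T(b-i,b+d+1)$ for $2\le i\le b$.

\emph{Step 4.} By Lemma~\ref{lem:fib}(3), the class of spectra $E$ of type $(2,q)$ for which $\Omega^\infty E$ satisfies $\T(e,q+d+1)$ is closed under extensions. It contains the spectra of type $(2,q+d+1)$, by Theorem~\ref{thm:abh}(1). It contains $S^{b+i,b}$ for $b\ge q$ and $2\le i\le b-e$, by Step 3. Lemma~\ref{lem:cells} now gives $(*_{d+1})$.

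The two assertions of the theorem follow from $(*_d)$ and Step 1 for all $d$.
\end{proof}

\subsection{Betti realization and infinite loop spaces}

Realization commutes with $\Sigma^\infty$, so there is a natural map of $C_2$-spaces
\[
\theta_E\colon\Re(\Omega^\infty E)\to\Omega^\infty\Re(E).
\]
The next result is an unstable counterpart of the comparison in \cite[Section 5]{Heard}. As there, it is enough to control the slices and the connectivity of the effective covers.

\begin{thm}\label{thm:theta}
If $E$ is a Tate spectrum of type $(2,2)$, then $\theta_E$ is an equivalence.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:bar}(3), a cofiber sequence of spectra of type $(2,2)$ gives a map of fiber sequences of simply connected $C_2$-spaces. Thus $\theta$ is an equivalence for all three terms if it is so for two. Both sides of $\theta$ also preserve finite products and filtered colimits.

We first treat the slices. Let $w\ge2$. The space $\Omega^\infty\Sigma^{2w,w}\M\Z$ is modeled by the infinite symmetric power of $S^{2w,w}$ \cite{VoeEM}, and $\Omega^\infty\Sigma^{w+w\sigma}H\underline\Z$ by that of $S^{w+w\sigma}$ \cite{dS}. Heller--Ormsby show that the comparison map between the realization of the first and the second is an equivalence on suspension spectra. Their equivalence $\Re\M\Z\simeq H\underline\Z$ is assembled from these maps; see \cite[Theorem 4.17]{HO} and its proof. The underlying and fixed point spaces are simply connected, so $\theta$ is an equivalence for $\Sigma^{2w,w}\M\Z$. By the first paragraph the same holds for $\Sigma^{w+i,w}\M A$, for every abelian group $A$ and every $i\ge2$, and for sums of such spectra. Hence it holds for every slice of $E$, and for $E/f_NE$.

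Next let $E'$ be any spectrum of type $(N,N)$, with $N\ge2$, and put $Z=\Omega^\infty E'$. The map $\theta_{E'}$ factors as
\[
\Re Z\to\Omega^\infty\Sigma^\infty\Re Z\to\Omega^\infty\Re E'.
\]
The $C_2$-space $\Re Z$ has $N$-connective fixed points and is $2N$-connective underlying. By the Freudenthal theorem and the tom Dieck splitting, the first map is an isomorphism on $\pi_i$ of both spaces for $i\le2N-2$. Let $\Psi$ be the fiber of $\Sigma^\infty Z\to E'$. It is effective and $1$-connective. Moreover $\Omega\Omega^\infty\Psi$ is the fiber of $Z\to\Omega^\infty\Sigma^\infty Z$, which is $(2N-1)$-connective. So $\Psi$ has type $(2N,0)$, and $\Re\Psi$ is $2N$-connective. Thus $\theta_{E'}$ is an isomorphism on $\pi_i$ for $i\le2N-2$.

Apply this to $E'=\Sigma^Nf_NE$ and loop $N$ times. We find that $\theta_{f_NE}$ is an isomorphism on $\pi_i$ for $i\le N-2$. By the five lemma $\theta_E$ is an isomorphism for $i\le N-3$, and $N$ is arbitrary.
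\end{proof}

\section{The stable comparison}\label{sec:stable}

In this section we compare the motivic and equivariant cohomology of quadrics, first with coefficients in $\MGL$ and then in any connective spectrum that satisfies $\T(0)$.

\subsection{Varieties of Rost type}

For a variety $X$ and a motivic spectrum $E$, let $C(X,E)$ be the cofiber of
\[
\map(\Sigma^\infty X_+,E)\to\map^{C_2}(\Sigma^\infty X(\C)_+,\Re E).
\]
Let $\mathcal C$ be the cofiber of $\unit\to\Re_*\Re\unit$, where $\Re_*$ is the right adjoint of $\Re$. The category $\SH(\R)$ is generated by dualizable objects, and $\Re$ preserves compact objects. The projection formula therefore gives $C(X,E)\simeq\map(\Sigma^\infty X_+,\mathcal C\otimes E)$. We use three consequences of the definition.
\begin{enumerate}
\item[(C1)] $C(X,-)$ preserves colimits. For an $\M\Z$-module $E$, the spectrum $C(X,E)$ depends only on the motive of $X$. For an $\MGL$-module $E$ there are Thom isomorphisms.
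\item[(C2)] If $E$ has type $(c,0)$, then $C(X,E)$ is $(c-2\dim X)$-connective.
\item[(C3)] If $\rho\in\pi_{-1,-1}\unit$ acts invertibly on $E$, then $C(X,E)=0$.
\end{enumerate}
The last is Bachmann's theorem \cite{BacR} that the functor of real points, which is $\Phi^{C_2}\circ\Re$, identifies $\SH(\R)[\rho^{-1}]$ with the category of spectra.

For $k\ge1$ let $R_k$ be the Rost motive of the symbol $\{-1,\dots,-1\}$ of length $k$. Thus $R_1$ is the motive of $\Spec\C$, and each $R_k$ becomes a sum of two pure Tate motives over $\C$.

\begin{defn}
A projective variety has \emph{Rost type} if its Chow motive is a finite sum of motives $\Z(j)[2j]$ and $R_k(j)[2j]$. A variety is \emph{admissible} if it has the form $\bar X\setminus D$, where $D\subset\bar X$ are smooth and projective of Rost type.
\end{defn}

\begin{exmp}\label{ex:quadric}
Anisotropic real quadrics are excellent, so they have Rost type by a theorem of Rost; see \cite[Section 7]{KM}. The motive of an isotropic quadric is a sum of pure Tate motives and a twist of the motive of its anisotropic part, so it has Rost type too. Complex quadrics are cellular over $\C$, and their motives are sums of twists of $R_1$. It follows that for any nondegenerate quadratic form $\varphi$ over $\R$ or $\C$, the affine quadric $\varphi=1$ is admissible.
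\end{exmp}

\subsection{The cohomology of Rost motives}

For a variety $X$ put
\[
W=W(X)=\bigoplus_{i,w}\pi_iC(X,\Sigma^{2w,w}\M\F_2),
\]
and call $i$ the \emph{degree}. When the map from motivic to Bredon cohomology is injective, $W$ is its cokernel, and a class in $H^{p,q}$ has degree $2q-p$. Thus $\tau$ has degree $2$, $\rho$ has degree $1$, and each Milnor operation $Q_m$ has degree $-1$. Put $W_0=W$ and $W_m=Q_mW_{m-1}$ for $m\ge1$.

\begin{lem}\label{lem:rost}
Let $X$ be projective of Rost type. In degrees $\ge0$ the following hold.
\begin{enumerate}
\item For $m\ge1$, the kernel of $Q_m$ on $W_{m-1}$ is $W_m$.
\item $W_m=0$ for $m$ large.
\end{enumerate}
\end{lem}

\begin{proof}
A morphism of Chow motives acts through a class in $H^{2*,*}$ of a Thom spectrum over a variety. Such a class is killed by all the Milnor operations. By the coproduct formula \cite[Proposition 13.4]{VoeP}, the morphism commutes with them. Tate twists do not change the degree, so we may treat $\Z$ and $R_k$ separately.

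For $\Z$, the group $W$ is the negative cone of the Bredon cohomology of a point, which lies in degrees $\le-4$. For $R_1$ it is $\F_2[\tau^{\pm1}]/\F_2[\tau]$, which lies in degrees $\le-2$. There is nothing to prove in these cases.

Let $k\ge2$. The motive $R_k$ is a summand of a quadric without real points, on whose Bredon cohomology $\tau$ is invertible. By \cite[Theorem 4.18]{HO}, the Bredon cohomology of $R_k$ is therefore $H^{**}(R_k)[\tau^{-1}]$.

Let $\cX$ be the \v Cech simplicial scheme of this quadric, and put $d=2^{k-1}-1$. By \cite[Section 4]{Voe2} there is a triangle
\[
M(\cX_+)(d)[2d]\to R_k\to M(\cX_+)\xrightarrow{\ \mu\ }M(\cX_+)(d)[2d+1],
\]
where $\mu\in H^{2d+1,d}(\cX)$. The mod $2$ cohomology of $\cX$ is known by \cite{OVV} and \cite[Theorem 5.8]{Yag}; see also \cite[Theorem 3.5]{Vis}. Over $\R$ the result is as follows. The groups $H^{p,q}(\cX)$ with $p\le q$ form the ring $\F_2[\tau,\rho]$. Those with $p>q$ have the basis
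\[
\rho^j\mu^uQ_\alpha\gamma,\qquad j,u\ge0,\quad\alpha\subseteq\{0,\dots,k-2\}.
\]
Here $Q_\alpha=\prod_{i\in\alpha}Q_i$, the class $\gamma\in H^{k,k-1}(\cX)$ satisfies $\tau\gamma=\rho^k$, and $\mu=Q_{k-2}\cdots Q_0\gamma$.

In $H^{**}(\cX)[\tau^{-1}]=\F_2[\tau^{\pm1},\rho]$ we have
\begin{equation}\label{eq:Q}
Q_i(\tau^a\rho^j)=\binom a{2^i}\tau^{a-2^i}\rho^{\,j+2^{i+1}-1}.
\end{equation}
Indeed, the coaction sends $\tau$ to $\tau+\rho\tau_0$, and $\tau_0^{2^i}\equiv\rho^{2^i-1}\tau_i$ modulo the $\xi_j$ \cite{VoeP}. This gives the formula for $a\ge0$. It extends to all $a$ because $Q_i$ commutes with multiplication by $\tau^{2^{i+1}}$. The formula accounts for the slice differentials in \cite[Section 6.2]{Heard}.

Put $x_j=\tau^{-1}\rho^j$, allowing $j<0$ by inverting $\rho$. By \eqref{eq:Q},
\[
Q_\alpha x_j=\tau^{-1-\sum_{i\in\alpha}2^i}\rho^{\,j+\sum_{i\in\alpha}(2^{i+1}-1)},\qquad \gamma=x_k,\qquad \mu=\tau^{-2^{k-1}}\rho^{2^k-1}.
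\]
So every monomial with negative exponent of $\tau$ can be written uniquely as $\mu^uQ_\alpha x_j$. It follows that $H^{**}(\cX)$ is the subring of $\F_2[\tau^{\pm1},\rho]$ spanned by $\F_2[\tau,\rho]$ and those monomials with $j\ge k$. In particular, $\mu$ acts injectively on this subring and on the quotient of $\F_2[\tau^{\pm1},\rho]$ by it. The triangle then shows that $H^{**}(R_k)=H^{**}(\cX)/\mu$ injects into its localization, and that
\[
W(R_k)=\F_2[\tau^{\pm1},\rho]\big/\bigl(H^{**}(\cX)+(\rho^{2^k-1})\bigr).
\]

A basis of $W(R_k)$ is given by the monomials $\mu^uQ_\alpha x_j$ with $j<k$ in which the exponent of $\rho$ lies between $0$ and $2^k-2$. Those with $u\ge1$ have degree at most $-2-2^k+(2^k-2)=-4$. Those with $u=0$ and $j<0$ have degree at most $-3$. For $u=0$ and $0\le j<k$, every subset $\alpha$ occurs. Hence, in degrees $\ge-2$, the group $W(R_k)$ agrees with the free module over the exterior algebra on $Q_0,\dots,Q_{k-2}$ generated by $x_0,\dots,x_{k-1}$.

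Freeness gives (1) for $m\le k-2$. The generators have degree at most $k-3$. So $W_m$ lies in negative degrees for $m\ge k-2$, which gives (2) and the remaining cases of (1).
\end{proof}

\subsection{Algebraic cobordism and Real bordism}

\begin{prop}\label{prop:mgl}
For all $w\in\Z$ and all $\ell$, the group $\pi_i\bigl(C(X,\Sigma^{2w,w}\MGL)/\ell\bigr)$ vanishes
\begin{enumerate}
\item for $i\ge0$, if $X$ is projective of Rost type;
\item for $i\ge1$, if $X$ is admissible.
\end{enumerate}
\end{prop}

\begin{proof}
Part (2) follows from (1), the Thom isomorphism, and the cofiber sequence $X_+\to\bar X_+\to\mathrm{Th}(N_D)$. We prove (1).

Suppose first that $\ell$ is odd. By the Hopkins--Morel--Hoyois theorem \cite{Hoy}, for every $N$ the spectrum $\MGL/\ell$ is a finite extension of spectra $\Sigma^{2j,j}\M\F_\ell$ and spectra of type $(N,N)$. By (C2) it is enough to treat $\M\F_\ell$. A transfer argument replaces $X$ by $X_\C$, and so by $\Spec\C$. The homotopy of $C(\Spec\C,\Sigma^{2w,w}\M\F_\ell)$ is zero for $w\ge0$, and is concentrated in degree $2w$ for $w<0$. This proves the claim.

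Now let $\ell=2$. Choose generators of the Lazard ring as in \cite[Section 6]{Hoy}, and let $\BP\langle m\rangle$ be the quotient of $\MGL_{(2)}$ by all of them except $v_1,\dots,v_m$. Put $\bb_m=\BP\langle m\rangle/2$, so that $\bb_0=\M\F_2$. There are cofiber sequences
\[
\Sigma^{2^{m+1}-2,2^m-1}\bb_m\xrightarrow{v_m}\bb_m\xrightarrow{p}\bb_{m-1}\xrightarrow{\partial}\Sigma^{2^{m+1}-1,2^m-1}\bb_m.
\]
Let $\iota_m\colon\bb_m\to\M\F_2$ be the projection. We claim that
\begin{equation}\label{eq:kinv}
\iota_m\partial=Q_m\iota_{m-1}.
\end{equation}
By \cite[Theorem 6.19]{Hoy}, the cohomology of $\BP\langle m\rangle$ is the quotient of the Steenrod algebra by the left ideal generated by $Q_0,\dots,Q_m$. So $Q_m$ of the generator is nonzero on $\BP\langle m-1\rangle$ and zero on $\BP\langle m\rangle$. It must therefore be the image under the boundary map of the generator of $H^{0,0}(\BP\langle m\rangle)=\F_2$. To deduce \eqref{eq:kinv}, take the external product with the bottom class of $\unit/2$. In the coproduct formula for $Q_m$ all other terms vanish, since $Q_m$ kills that class and $Q_0,\dots,Q_{m-1}$ kill the generator for $\BP\langle m-1\rangle$.

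Let $G_m=\bigoplus_{i,w}\pi_iC(X,\Sigma^{2w,w}\bb_m)$, graded by $i$. We show by induction that in degrees $\ge0$ the map $\iota_m\colon G_m\to W$ is injective with image $W_m$. Let $x\in G_m$ have degree $\ge0$. By \eqref{eq:kinv}, the class $\iota_mx=\iota_{m-1}px\in W_{m-1}$ is killed by $Q_m$. By Lemma~\ref{lem:rost}(1) and induction, there is $y\in G_{m-1}$ with
\[
\iota_{m-1}px=Q_m\iota_{m-1}y=\iota_{m-1}p\partial y.
\]
As $\iota_{m-1}$ is injective in this degree, $x=\partial y+v_mx'$ for some $x'$ of the same degree as $x$. Hence $v_mx=v_m^2x'$. Repeating the argument shows that $v_mx$ is divisible by every power of $v_m$. By (C2), the part of $G_m$ in a fixed degree vanishes for $w$ large, so $v_mx=0$. Thus $p$ is injective in degrees $\ge0$, and so is $\iota_m$. Its image is $W_m$, by the display and \eqref{eq:kinv}.

By Lemma~\ref{lem:rost}(2), there is an $m$ such that $G_m$ vanishes in degrees $\ge0$. For every $N$, the spectrum $\MGL/2$ is a finite extension of spectra $\Sigma^{2j,j}\bb_m$ and spectra of type $(N,N)$. Another application of (C2) completes the proof.
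\end{proof}

\subsection{Descent from algebraic cobordism}\label{sec:descent}

Fix $X$ and $\ell$, and write $\bar C(E)=C(X,E/(\ell,\rho))$. There is a cofiber sequence
\begin{equation}\label{eq:rho}
\Sigma C(X,\Sigma^{-2,-1}E)/\ell\xrightarrow{\rho}C(X,E)/\ell\to\bar C(E).
\end{equation}

\begin{lem}\label{lem:remainder}
If $R$ is a Tate spectrum of type $(0,N)$, then $\bar C(R)$ is $(N-2\dim X-1)$-connective.
\end{lem}

\begin{proof}
Put $d=\dim X$. The realization of $\unit/\rho$ is the dual of $(C_2)_+$. So the equivariant term in $\bar C(R)$ is the spectrum of nonequivariant maps from $X(\C)$ to $\Re R/\ell$, and this is $(N-2d)$-connective.

For the motivic term, let $F$ be the function field of a component of an \'etale $X$-scheme. The field $F(\sqrt{-1})$ has cohomological dimension at most $d$. Hence in Galois cohomology with coefficients $\mu_\ell^{\otimes w}$, the kernel and cokernel of multiplication by $\rho$ vanish above degree $d$. By the Beilinson--Lichtenbaum theorem, the cone of $\rho\colon\F_\ell(w-1)[-1]\to\F_\ell(w)$ has no cohomology above degree $d$ at $F$. Its cohomology sheaves are unramified, so they vanish on $X$ in those degrees. It follows that $\map(\Sigma^\infty X_+,\Sigma^{w,w}\M\F_\ell/\rho)$ is $(w-2d)$-connective.

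Each $s_wR/\ell$ is a sum of spectra $\Sigma^{w+i,w}\M\F_\ell$ with $i\ge0$ and $w\ge N$. Since $R$ is connective and $\R$ has finite virtual cohomological dimension, the slice convergence theorem of \cite[Section 5]{BEO} gives
\[
R/(\ell,\rho)\simeq\lim_q\,(R/f_qR)/(\ell,\rho).
\]
The motivic term is therefore $(N-2d-1)$-connective.
\end{proof}

\begin{thm}\label{thm:stable}
Let $X$ be admissible, and let $E$ be a spectrum of type $(0,0)$ that satisfies $\T(0)$. Then $\pi_i(C(X,E)/\ell)=0$ for all $i\ge1$ and all $\ell$. Consequently the fiber of $C(X,E)\to C(X,E)\otimes\Q$ has no homotopy in degrees $\ge0$.
\end{thm}

\begin{proof}
We first show that $\pi_i\bar C(E)=0$ for $i\ge3$. For $\Sigma^{2b,b}\MGL$ this follows from Proposition~\ref{prop:mgl} and \eqref{eq:rho}.

The fiber $\overline\MGL$ of $\unit\to\MGL$ has type $(0,1)$ \cite[Theorem 5.7]{SO} and satisfies $\T(0)$. So for every $N$, the spectrum $E$ is a finite extension of the spectra $\MGL\otimes\overline\MGL^{\otimes s}\otimes E$, for $s<N$, and a Tate spectrum of type $(0,N)$. Apply Lemma~\ref{lem:cells} to each $\overline\MGL^{\otimes s}\otimes E$. We find that $E$ is a finite extension of spectra $\Sigma^{2b-j,b}\MGL$ with $j\ge0$, and Tate spectra of type $(0,N)$. The claim follows from Lemma~\ref{lem:remainder} by taking $N$ large.

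The claim also applies to $\Sigma^{2w,w}E$ for $w\ge1$. By \eqref{eq:rho}, for $i\ge1$ all maps in the sequence
\[
\pi_i(C(X,E)/\ell)\xrightarrow{\rho}\pi_{i+1}(C(X,\Sigma^{2,1}E)/\ell)\xrightarrow{\rho}\pi_{i+2}(C(X,\Sigma^{4,2}E)/\ell)\to\cdots
\]
are injective. The colimit is $\pi_i(C(X,E[\rho^{-1}])/\ell)$, which is zero by (C3). This proves the first assertion.

The fiber in the second assertion has torsion homotopy groups, and it agrees with $C(X,E)$ modulo every $\ell$. By the first assertion, its homotopy groups in degrees $\ge0$ have no $\ell$-torsion for any $\ell$.
\end{proof}

\section{Vector bundles}\label{sec:bundles}

We now apply the stable comparison to the layers of the tower of Section~\ref{sec:spaces}.

\subsection{The comparison theorem}

For a variety $X$ and a pointed motivic space $Y$, realization gives a map of spaces of unpointed maps
\[
\phi_Y\colon\Map(X,Y)\to\Map^{C_2}(X(\C),\Re Y).
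\]
If $Y=\Omega^\infty E$ with $E$ Tate of type $(2,2)$, then by Theorem~\ref{thm:theta} the map $\phi_Y$ is obtained by applying $\Omega^\infty$ to a map of spectra with cofiber $C(X,E)$.

\begin{thm}\label{thm:comparison}
Let $X$ be admissible, and let $Y$ be a space of type $(2,2)$ that satisfies $\T(0)$. Let $E$ be a finite sum of spectra $\Sigma^{a,b}\M\Q$ of type $(2,2)$, and put $B=\Omega^\infty E$. Suppose that $f\colon Y\to B$ is a pointed map which, after base change to $\C$, is an isomorphism on rationalized homotopy sheaves. Then the square
\[
\begin{tikzcd}
\Map(X,Y)\arrow{r}{\phi_Y}\arrow{d}&\Map^{C_2}(X(\C),\Re Y)\arrow{d}\\
\Map(X,B)\arrow{r}{\phi_B}&\Map^{C_2}(X(\C),\Re B)
\end{tikzcd}
\]
is cartesian. In particular, $\phi_Y$ is surjective on $\pi_0$ if $\pi_0C(X,E)=0$, and bijective on $\pi_0$ if in addition $\pi_1C(X,E)=0$.
\end{thm}

\begin{proof}
The map $f$ induces maps $P_i(Y)\to P_i(B)$ and $K_i(Y)\to K_i(B)$. By Theorem~\ref{thm:loops}, each $K_i(Y)$ satisfies $\T(0)$.

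Working stalkwise, one sees that a simply connected motivic space with uniquely divisible homotopy sheaves has a rational suspension spectrum. Similarly, a map of simply connected motivic spaces that is an isomorphism on rationalized homotopy sheaves is a rational stable equivalence. The tower commutes with base change to $\C$. By induction on $i$, it follows that $K_i(B)$ is rational and that the cofiber of $K_i(Y)\otimes\Q\to K_i(B)$ vanishes over $\C$.

The rational stable category is the product of the category of rational motives and a factor on which $\rho$ is invertible \cite{CD,BacR}. Base change to $\C$ is conservative on the first factor. So the cofiber is $\rho$-periodic and has zero motive. We conclude that $K_i(B)$ is Tate and, by (C3), that
\[
C(X,K_i(B))\simeq C(X,K_i(Y))\otimes\Q.
\]

For a map $g\colon Y'\to B'$ of pointed spaces, form the square as in the statement, and let $\delta(g)$ be the map from $\Map(X,Y')$ to the pullback of the other three terms. Take $g$ to be $\Omega^\infty\Sigma K_i(Y)\to\Omega^\infty\Sigma K_i(B)$. By Theorem~\ref{thm:theta}, $\delta(g)$ is obtained by applying $\Omega^\infty$ to a map of spectra whose fiber is the fiber of $C(X,K_i(Y))\to C(X,K_i(Y))\otimes\Q$. By Theorem~\ref{thm:stable} this fiber has no homotopy in degrees $\ge0$. Hence $\delta(g)$ is an inclusion of components.

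By Lemma~\ref{lem:bar}(3), the fiber sequences $P_{i+1}\to P_i\to\Omega^\infty\Sigma K_i$ induce a map of fiber sequences whose three components are the corresponding maps $\delta$. On the bases it is an inclusion of components. So if it is an equivalence on total spaces, it is an equivalence on fibers. By induction, $\delta(P_i(Y)\to P_i(B))$ is an equivalence for all $i$.

By Lemma~\ref{lem:tower}, the fibers of $Y\to P_i(Y)$ and $B\to P_i(B)$ are $(i+2)$-connective, as are their realizations. Both $X$ and $X(\C)$ are finite dimensional. Each corner of the square is therefore the limit of the corresponding corners for the $P_i$, and $\delta(f)$ is an equivalence.

For the last assertion, note that the fibers of $\phi_B$ are nonempty if $\pi_0C(X,E)=0$, and are also connected if $\pi_1C(X,E)=0$. Every fiber of $\phi_Y$ is a fiber of $\phi_B$.
\end{proof}

It remains to understand the rational terms. Put $c(j)=C(\Spec\C,\Sigma^{2j,j}\M\Q)$ for $j\in\Z$.

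\begin{lem}\label{lem:rational}
We have $\pi_ic(j)=0$ for $i=-1,0,1$ and all $j$, and $\pi_2c(j)=0$ for $j\ne1$. If $X$ is admissible, then $\pi_iC(X,\Sigma^{2j,j}\M\Q)=0$ for $i=0,1$ and all $j$.
\end{lem}

\begin{proof}
The group $\pi_ic(j)$ is an extension of the kernel in degree $i-1$ by the cokernel in degree $i$ of the maps
\[
H^{2j-i,j}(\Spec\C;\Q)\to H^{2j-i}(\mathrm{pt};\Q).
\]
The target vanishes unless $i=2j$. For $i\le0$ the source vanishes unless $i=j=0$, in which case the map is an isomorphism. For $i=1$ the source vanishes unless $j=1$. This proves the first assertion.

If $X$ is projective of Rost type, then $C(X,\Sigma^{2j,j}\M\Q)$ is a retract of $C(X_\C,\Sigma^{2j,j}\M\Q)$, which is a finite sum of spectra $c(j')$. Its homotopy therefore vanishes in degrees $-1$, $0$ and $1$. The admissible case follows from the cofiber sequence $X_+\to\bar X_+\to\mathrm{Th}(N_D)$.
\end{proof}

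We will use the following two maps, which are isomorphisms on rationalized homotopy sheaves over $\C$ by \cite[Section 5]{AFHl}:
\begin{equation}\label{eq:rational}
(c_2,\dots,c_r)\colon BSL_r\to\prod_{j=2}^r\Omega^\infty\Sigma^{2j,j}\M\Q,\qquad \A^r\setminus0\to\Omega^\infty\Sigma^{2r-1,r}\M\Q.
\end{equation}
A vector bundle is \emph{oriented} if it is equipped with a trivialization of its determinant. A \emph{Real} bundle on a $C_2$-space is a complex vector bundle with a conjugate-linear lift of the involution.

\begin{thm}\label{thm:bundles}
Let $X$ be an admissible affine variety and let $r\ge2$. Then realization is a bijection from the isomorphism classes of oriented algebraic vector bundles of rank $r$ on $X$ to those of oriented Real vector bundles of rank $r$ on $X(\C)$.
\end{thm}

\begin{proof}
The first set is $\pi_0\Map(X,BSL_r)$ by \cite{AHW}. The realization of $BSL_r$ is the bar construction on $SL_r(\C)$, with fixed points $BSL_r(\R)$. Since $H^1(C_2,SL_r(\C))$ is trivial, this $C_2$-space classifies oriented Real bundles.

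There are cofiber sequences $BSL_{r-1}\to BSL_r\to\mathrm{Th}(\gamma_r)$, where $\gamma_r$ is the universal bundle and $BSL_1=*$. The Thom space has type $(r,r)$, and its motive is $\Sigma^{2r,r}M((BSL_r)_+)$. Induction on $r$ and on the weight shows that $BSL_r$ has type $(2,2)$ and satisfies $\T(0)$. Now apply Theorem~\ref{thm:comparison} and Lemma~\ref{lem:rational} to the first map in \eqref{eq:rational}.
\end{proof}

\subsection{Some examples}

Let $X=\Spec A_n$, which is admissible by Example~\ref{ex:quadric}. Its complex points are the vectors $x+iy$ with $|x|^2-|y|^2=1$ and $x\cdot y=0$. Shrinking $y$ gives an equivariant deformation retraction onto $S^n$, on which $C_2$ acts trivially. So Real bundles on $X(\C)$ correspond to real bundles on $S^n$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The ring $A_1$ is a Dedekind domain whose class group has order two and is generated by the M\"obius bundle. This settles the case $n=1$.

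For $n\ge2$ the ring $A_n$ has trivial Picard group and $S^n$ is simply connected. So all bundles on both sides are orientable, and we may assume $r\ge2$. Surjectivity follows from Theorem~\ref{thm:bundles}. Suppose that $g$ is a topological isomorphism between two algebraic bundles, and choose algebraic orientations. The function $\det g$ has constant sign on $S^n$. After changing the sign of one orientation, we may assume that it is positive. Then $(\det g)^{-1/r}g$ is an oriented isomorphism, and the two bundles are algebraically isomorphic by Theorem~\ref{thm:bundles}.

For the complex case apply Theorem~\ref{thm:bundles} to $X_\C$. Its space of complex points is equivalent to $C_2\times S^n$, on which Real bundles are complex bundles on $S^n$. For $n\ge3$ the Picard group of $X_\C$ and the group $H^2(S^n;\Z)$ vanish, and every map $S^n\to\C^\times$ has an $r$-th root. The same argument then applies.
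\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $r\ge3$ the space $Y=\A^r\setminus0$ has type $(r-1,r)$ and satisfies $\T(1)$. By \cite[Theorem 2.1]{FasU} and \cite{AHW}, we have $\pi_0\Map(X,Y)=\Um_r(A_n)/\mathrm E_r(A_n)$. The target of $\pi_0\phi_Y$ is $[S^n,\R^r\setminus0]=\pi_n(S^{r-1})$.

Apply Theorem~\ref{thm:comparison} to the second map in \eqref{eq:rational}, so that $C(X,E)=\Sigma^{-1}C(X,\Sigma^{2r,r}\M\Q)$. Lemma~\ref{lem:rational} gives $\pi_0C(X,E)=0$, and hence surjectivity.

Put $m=\lceil n/2\rceil$. Over $\C$ the quadric $X_\C$ has motive $\Z\oplus\Z(m)[n]$. So $C(X,\Sigma^{2r,r}\M\Q)$ is a retract of
\[
c(r)\oplus\Sigma^{2m-n}c(r-m).
\]
By Lemma~\ref{lem:rational}, the group $\pi_2$ of this spectrum vanishes unless $n=2m$ and $r-m=1$. Thus $\pi_1C(X,E)=0$ for $n\ne2r-2$, which gives injectivity.
\end{proof}

\begin{exmp}
Theorem~\ref{thm:A} shows that every projective $A_n$-module of rank two is free when $n\ge3$. It also identifies the stably free $A_n$-modules of rank $r$ with the stably trivial bundles of rank $r$ on $S^n$.
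\end{exmp}

\begin{exmp}
The complement of the quadric $x_0^2+\dots+x_n^2=0$ in $\mathbb P^n$ is affine and admissible. Its complex points retract equivariantly onto $\R\mathrm P^n$. By Theorem~\ref{thm:bundles}, oriented algebraic bundles on it of any rank $r\ge2$ correspond bijectively to oriented real bundles on $\R\mathrm P^n$. The theorem also applies to the affine quadric $x_0^2+\dots+x_n^2=-1$, which has no real points. There it identifies oriented algebraic bundles with oriented Real bundles on the sphere with the antipodal involution.
\end{exmp}

\end{document}
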